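\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{conjecture}[mydef]{Conjecture}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{hypothesis}[mydef]{Hypothesis}
\newtheorem{defin}[mydef]{Definition}
\newtheorem{remark}[mydef]{Remark}
\newtheorem{notation}[mydef]{Notation}
\newtheorem{fact}[mydef]{Fact}

\newcommand{\sea}{\mathfrak{C}}
\newcommand{\Ll}{\mathbb{L}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Dp}{\operatorname{Dp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\nf}[1]{\mathrel{\downarrow_{#1}}}
\newcommand{\na}{\subseteq_{\mathrm{na}}}
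\newcommand{\tleq}{\trianglelefteq}

\title[The main gap in universal theories]{Shelah's main gap in universal theories of arbitrary cardinality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove Shelah's main gap for universal first-order theories in vocabularies of any size. The proof is in ZFC, the theory need not be complete, and all models are counted, with no saturation requirement:

  \begin{thm}\label{abstract-thm}
    Let $T$ be a universal theory in a vocabulary of size at most $\kappa \ge \aleph_0$. If $T$ has fewer than $2^\lambda$ models of size $\lambda$ for \emph{some} $\lambda > 2^\kappa$, then there is $\gamma < (2^\kappa)^+$ such that \emph{every} model of $T$ is generated by an independent tree, of rank at most $\gamma$, of elementary submodels of size at most $\kappa$. Moreover $I (\aleph_\alpha, T) \le \beth_{\gamma + 1} (|\alpha| + \kappa)$ for all $\alpha$.
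  \end{thm}

  The key step is a result that needs only stability:

  \begin{thm}\label{abstract-thm-2}
    Let $T$ be a universal theory all of whose completions are stable. If two elementary submodels of $M \models T$ are independent over a common elementary submodel, then they generate an elementary submodel of $M$.
  \end{thm}

  Both results extend to all theories whose models are closed under intersections. This yields the main gap for a family of nonelementary universal classes. The case of an arbitrary universal $\Ll_{\infty, \omega}$ theory is not settled here.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Write $I (\lambda, K)$ for the number of isomorphism types of members of $K$ of cardinality $\lambda$. Shelah's classification theory culminates in the following dichotomy \cite[XII.6.1]{shelahfobook}.

\begin{fact}[The main gap]
  Let $T$ be a countable complete first-order theory. Either $I (\lambda, T) = 2^\lambda$ for every uncountable $\lambda$, or $I (\aleph_\alpha, T) < \beth_{\omega_1} (|\alpha| + \aleph_0)$ for every $\alpha > 0$.
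\end{fact}

The upper bound comes from a structure theorem: each model is prime over a well-founded independent tree of countable submodels. Let us say that \emph{the main gap holds} for a class $K$ if either $I (\lambda, K) = 2^\lambda$ for all sufficiently large $\lambda$, or there are $\gamma$ and $\kappa$ such that $I (\aleph_\alpha, K) \le \beth_\gamma (|\alpha| + \kappa)$ for all $\alpha$. Two extensions of Shelah's theorem have been sought since the 1980s. For the first see \cite[\S 4]{sh702}, and for the second \cite{sh300} and \cite[Chapter V]{shelahaecbook2}.

\begin{conjecture}\label{conj-unc}
  The main gap holds for first-order theories of every cardinality.
\end{conjecture}

\begin{conjecture}\label{conj-univ}
  The main gap holds for every universal class, i.e.\ every class of structures closed under isomorphisms, substructures, and unions of chains.
\end{conjecture}

Shelah's work on universal classes stops short of a decomposition theorem. Vasey \cite{vasey-universal-2} used it to treat the smallest possible spectrum: a universal class with a single model in some large cardinal has a single model in all large cardinals. Hyttinen and Kangas \cite{hyttinen-kangas} described the models of such classes. Eventual categoricity was then proved for multiuniversal classes \cite{abv} and, from large cardinals, for abstract elementary classes \cite{shelah-vasey}. A recent preprint \cite{openai} gives a ZFC proof for abstract elementary classes. The natural next question is what happens when there is more than one model.

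We prove the case common to Conjectures \ref{conj-unc} and \ref{conj-univ}, and somewhat more of each. A theory \emph{admits intersections} if a nonempty intersection of submodels of one of its models is again a model. Every universal theory has this property.

\textbf{Main Theorem \ref{main-thm}.}
  Let $T$ be a first-order theory that admits intersections, in a vocabulary of size at most $\kappa \ge \aleph_0$. Either $I (\lambda, T) = 2^\lambda$ for \emph{all} $\lambda > 2^\kappa$, or there is $\gamma < (2^\kappa)^+$ such that $I (\aleph_\alpha, T) \le \beth_{\gamma + 1} (|\alpha| + \kappa)$ for \emph{all} $\alpha$. In the latter case each model is the closure of an independent tree, of rank at most $\gamma$, of elementary submodels of size at most $\kappa$.

The dividing line is that every completion of $T$ is superstable, has NDOP, and is shallow. No condition on omitting types is needed. We deduce the main gap for the universal classes that we call locally elementary (Corollary \ref{loc-elem-cor}), and for the definably or algebraically closed sets of an arbitrary theory (Corollary \ref{closed-sets-cor}).

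Published main gap theorems beyond countable first-order theories are of three kinds. Some count only suitably saturated models \cite[Chapter X]{shelahfobook}, \cite{hyttinen-shelah}. Others assume a property, such as total transcendence or excellence, that supplies prime models \cite{sh132, grossberg-hart, grossberg-lessmann}. Finally, there are structure theories for Horn theories and varieties \cite{palyutin-starchenko, hsv}, which exploit direct products. The closest result to ours is due to Shelah and Buechler \cite{shelah-buechler}: in a superstable theory with NDOP, of any size, every model is \emph{minimal} over an independent tree. This does not bound the number of models, because a minimal model over a tree need not be determined by the tree. For countable theories Shelah closes that gap with the omitting types theorem, which fails in uncountable vocabularies.

Our replacement is Theorem \ref{generation-thm}, which says that nothing has to be added to the closure of an independent tree. The closure is a model of $T$, although a priori of a different completion. We show by induction on $n$ that it is $\Sigma_n$-elementary. If a witness were missing at level $n + 1$, we could arrange elementary submodels in a comb whose closure has the order property. This is where we use stability of \emph{all} the completions.

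The idea of using the order property to show that an amalgam is closed goes back to \cite[V.B]{shelahaecbook2}, where it is applied to averages of quantifier-free types. For universal theories in relational vocabularies, Theorem \ref{generation-thm} follows from work of Baldwin and Shelah \cite{baldwin-shelah-monadic} and of Braunfeld and Laskowski \cite{braunfeld-laskowski}. Section \ref{amalg-sec} contains the new argument. Section \ref{structure-sec} combines it with the methods of \cite{shelah-buechler}, and the nonstructure theorems we use are Shelah's.

We prove neither conjecture in full. In particular, Conjecture \ref{conj-univ} remains open for general universal $\Ll_{\omega_1, \omega}$ sentences. Remark \ref{limit-rmk} shows where the method stops.

The reader should know forking, orthogonality, and regular types, as presented in \cite{pillaybook}. No knowledge of abstract elementary classes is required.

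\section{Preliminaries}

Throughout, $T$ is a first-order theory, possibly incomplete, in a vocabulary $\tau$, and $\kappa \ge |\tau| + \aleph_0$. A \emph{completion} of $T$ is a theory $\Th (M)$ with $M \models T$. A \emph{submodel} is a substructure that satisfies $T$. The letters $a, b, c, u, v$ and $x, y, z$ stand for finite tuples. As is customary in stability theory, $\tau$ may be many-sorted. This generality is needed only for Corollary \ref{loc-elem-cor}.

The following notion was studied by Rabin \cite{rabin}. The name comes from \cite{baldwin-shelah-nonlocality}.

\begin{defin}\label{cl-def}
  $T$ \emph{admits intersections} if the intersection of any family of submodels of a model of $T$ is either empty or a model of $T$. In this case, for $M \models T$ and nonempty $X \subseteq M$, let $\cl^M (X)$ be the least submodel of $M$ containing $X$.

  An existential formula $\alpha (z, y)$ is a \emph{closure formula} if for all $M \models T$, $M \models \alpha (a, b)$ implies that the coordinates of $a$ lie in $\cl^M (b)$.
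\end{defin}

If $T$ is universal, then $\cl^M (X)$ is the substructure generated by $X$, and the only closure formulas one needs are those of the form $z = t (y)$. The theory of algebraically closed fields is an example that is not universal.

\begin{lem}\label{cl-lem}
  Assume that $T$ admits intersections. Let $M \models T$ and let $X \subseteq M$ be nonempty.
  \begin{enumerate}
    \item\label{cl-1} $\|\cl^M (X)\| \le |X| + \kappa$. If $M \subseteq N \models T$, then $\cl^M (X) = \cl^N (X)$.
    \item\label{cl-2} A tuple $a$ lies in $\cl^M (X)$ if and only if $M \models \alpha (a, b)$ for some closure formula $\alpha$ and some $b$ from $X$.
    \item\label{cl-3} If $\alpha$ is a closure formula, then $\alpha (z, b)$ has finitely many solutions in $M$.
  \end{enumerate}
  In particular $\cl^M$ has finite character and $\cl^M (X) \subseteq \acl (X)$.
\end{lem}
\begin{proof} \
  \begin{enumerate}
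    \item The bound is the L\"owenheim-Skolem theorem. Since $M$ is a submodel of $N$ containing $X$, we have $\cl^N (X) \subseteq M$. Each of the two closures therefore contains the other.
    \item One direction is clear. Suppose that $a$ lies in $\cl^M (X)$. Add a unary predicate $P$. Consider the theory consisting of $T$, the diagram of $M$, and axioms saying that $P$ is a submodel containing $X$. In a model $N$ of this theory, $P \cap M$ is a submodel containing $X$. So the theory proves that $a$ lies in $P$. The proof uses only finitely many elements $b$ of $X$, and a single quantifier-free $\rho (a, b, e)$ from the diagram. Then $\exists w\, \rho (z, y, w)$ is a closure formula.
    \item Otherwise $\alpha (z, b)$ has more than $\kappa$ solutions in some elementary extension of $M$, contradicting (\ref{cl-1}). \qedhere
  \end{enumerate}
\end{proof}

In the rest of this section we work in a monster model $\sea$ of a complete theory $T'$ in the vocabulary $\tau$, and a \emph{model} is a small elementary submodel of $\sea$. We write $X \nf{A} Y$ for forking independence. Symmetry, transitivity, extension, and stationarity over models will be used freely.

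\begin{fact}\label{stable-facts}
  Assume that $T'$ is stable, and let $A$ be a model.
  \begin{enumerate}
    \item\label{coheir} If $b \nf{A} X$, then $\tp (b / A X)$ is finitely satisfiable in $A$.
    \item\label{definability} \cite[1.2.2]{pillaybook} For every $b$ and every $\theta (x; y)$ there is a formula $d (y)$ over $A$ such that $\models \theta (b; c) \leftrightarrow d (c)$ whenever $b \nf{A} c$. We call it the \emph{$\theta$-definition} of $\tp (b / A)$. It may be taken to be a positive Boolean combination of formulas $\theta (e; y)$ with $e$ from $A$.
    \item\label{isolation} Let $X$ be any set and $\theta (x; y)$ a formula. Every consistent formula $\delta_0 (x)$ over $X$ is implied by a consistent formula $\delta (x)$ over $X$ that decides $\theta (x; e)$ for every $e$ from $X$.
  \end{enumerate}
\end{fact}

For (\ref{isolation}), note that a counterexample could be split indefinitely into a binary tree of instances of $\theta$, contradicting stability.

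Now assume that $T'$ is superstable. We allow imaginary elements, but $\cl$ will be applied only to real ones. An \emph{a-model} is a model realizing every strong type over each of its finite subsets. A set $X$ is \emph{dominated by $a$ over $A$} if $a \nf{A} Y$ implies $X \nf{A} Y$ for all $Y$. We recall the following from \cite[Chapter V and X.1]{shelahfobook}.

\begin{fact}\label{orth-facts} \
  \begin{enumerate}
    \item\label{orth-base} Let $A \prec B$ be models and $p \in S (B)$. If $p \perp A$ and $B \nf{A} A'$, then $p \perp A'$.
    \item\label{orth-reg} If $p$ and $q$ are nonorthogonal regular types, then $p \perp A$ if and only if $q \perp A$.
    \item\label{orth-amodel} A regular type that is nonorthogonal to an a-model $A$ is nonorthogonal to a regular type over $A$.
    \item\label{orth-dom} If $A$ is an a-model and the finite tuple $b$ is dominated by $a$ over $A$, then $b$ lies in some a-prime model over $A a$.
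  \end{enumerate}
\end{fact}

$T'$ has \emph{NDOP} if, whenever $M_0 \prec M_1, M_2$ are a-models with $M_1 \nf{M_0} M_2$, every nonalgebraic type over an a-prime model over $M_1 M_2$ is nonorthogonal to $M_1$ or to $M_2$.

Assuming NDOP, the \emph{depth} of a regular type $p = \tp (a / A)$ over an a-model $A$ is defined as a foundation rank. We have $\Dp (p) \ge \beta + 1$ if and only if there is a regular type $q$ over an a-prime model over $A a$ with $q \perp A$ and $\Dp (q) \ge \beta$. Depth depends only on the parallelism class, so it is defined for all regular types. $T'$ is \emph{shallow} if every depth is an ordinal. For brevity, call $T'$ \emph{good} if it is superstable, has NDOP, and is shallow.

\begin{fact}[Shelah]\label{shelah-facts} \
  \begin{enumerate}
    \item\label{nonstructure} \cite[VIII.3.4, X.2.5, X.5.1]{shelahfobook} If $T'$ is not good, then $I (\lambda, T') = 2^\lambda$ for all $\lambda > 2^\kappa$.
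    \item\label{depth-bound} \cite[X.4]{shelahfobook} If $T'$ is good, then the depths of its regular types are bounded by an ordinal below $(2^\kappa)^+$.
  \end{enumerate}
\end{fact}

Following \cite{shelah-buechler}, write $N \na M$ if $N \prec M$ and every formula $\varphi (x, a)$ over $N$ with a solution in $M \setminus N$ has a solution in $N \setminus \acl (a)$, where imaginaries are allowed. This relation is transitive. Any subset of $M$ of size at most $\kappa$ is contained in some $N \na M$ of size at most $\kappa$. The next results hold for superstable theories of any cardinality.

\begin{fact}[\cite{shelah-buechler}, see also {\cite[Section 8.3]{pillaybook}}]\label{sb-facts}
  Assume that $T'$ is superstable, and let $N \prec M$ be models.
  \begin{enumerate}
    \item\label{sb-regular} If $N \neq M$, then there is $c \in M^{\mathrm{eq}}$ such that $\tp (c / N)$ is regular.
    \item\label{sb-three} (Three-model lemma) Suppose that $N_0 \prec N$, $N_0 \na M$, $c \in M^{\mathrm{eq}}$, and $\tp (c / N)$ is regular and nonorthogonal to $N_0$. Then there is $b \in M^{\mathrm{eq}}$ such that $b \nf{N_0} N$ and $\tp (b / N_0)$ is regular and nonorthogonal to $\tp (c / N)$.
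    \item\label{sb-hull} If $N \na M$, $\|N\| \le \kappa$, and $b \in M^{\mathrm{eq}}$, then there is $N' \na M$ of size at most $\kappa$ that contains $N b$ and is dominated by $b$ over $N$.
  \end{enumerate}
\end{fact}

\section{Closures of independent models}\label{amalg-sec}

\begin{hypothesis}\label{stable-hyp} \
  \begin{enumerate}
    \item $T$ admits intersections.
    \item \emph{Every} completion of $T$ is stable.
    \item $\sea$ is a monster model of one of the completions, and $\cl := \cl^{\sea}$.
  \end{enumerate}
\end{hypothesis}

The word \emph{model}, used alone, still means a small elementary submodel of $\sea$. Thus $\cl (X)$ satisfies $T$, but in general it is not a model in this sense.

We begin with a lemma that brings witnesses over a larger base back to the original base. It holds in any stable theory and is essentially a case of Shelah's lemma on stable systems \cite[XII.2.5]{shelahfobook}. We prove the form we need.

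\begin{lem}\label{reflection-lem}
  Let $A \prec B, C$ be models with $B \nf{A} C$, and let $b \in B$, $c \in C$. Suppose that there are a model $A' \succ A$ and tuples $u, v$ such that:
  \begin{enumerate}
    \item $b \nf{A} A'$ and $c \nf{A} A'$.
    \item $u b \nf{A'} v c$.
    \item $\models \theta (u, b; v, c)$.
  \end{enumerate}
  Then there are $u' \in B$ and $v' \in C$ such that $\models \theta (u', b; v', c)$.
\end{lem}
\begin{proof}
  Let $d$ be the $\theta$-definition of $\tp (v c / A')$. Thus $\models \theta (u_0, b; v, c) \leftrightarrow d (u_0, b)$ whenever $u_0 b \nf{A'} v c$. In particular $\models d (u, b)$. By Fact \ref{stable-facts}.(\ref{isolation}), there is a consistent formula $\delta (x, b, a)$, with $a \in A'$, that implies $d (x, b)$ and decides $\theta (x, b; e)$ for every $e$ from $A'$.

  \underline{Claim}: $\delta (x, b, a)$ implies $\theta (x, b; v, c)$.

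  \underline{Proof of Claim}: Choose a solution $u_0$ of $\delta (x, b, a)$ with $u_0 \nf{A' b} v c$. Since $b \nf{A'} v c$, we get $u_0 b \nf{A'} v c$, and so $\models \theta (u_0, b; v, c)$. If the claim fails, then $v c$ satisfies the formula in $w$, over $A' b$, which says that $\delta (x, b, a)$ does not decide $\theta (x, b; w)$. By Fact \ref{stable-facts}.(\ref{coheir}), some $e$ from $A'$ satisfies it too. This contradicts the choice of $\delta$. $\dagger_{\text{Claim}}$

  Let $\chi (b; a, v, c)$ be the statement
  $$
  \exists x\, \delta (x, b, a) \;\wedge\; \forall x \left(\delta (x, b, a) \rightarrow \theta (x, b; v, c)\right),
  $$
  which we have just shown to be true. Let $\chi^\ast$ be the $\chi$-definition of $\tp (b / A)$. From $b \nf{A} A'$ and $b \nf{A'} v c$ we get $b \nf{A} a v c$, so $\models \chi^\ast (a, v, c)$. Since $a \nf{A} c$, there is $a' \in A$ such that $\models \exists y\, \chi^\ast (a', y, c)$. As $C$ is a model, we can pick $v' \in C$ with $\models \chi^\ast (a', v', c)$. Now $b \nf{A} C$, so $\models \chi (b; a', v', c)$. Finally, $B$ is a model, so it contains a solution $u'$ of $\delta (x, b, a')$. Then $\models \theta (u', b; v', c)$.
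\end{proof}

\begin{notation}
  We write $C \prec_n \sea$ if $C$ is a substructure of $\sea$ and every $\Sigma_n$ formula with parameters in $C$ has the same truth value in $C$ as in $\sea$.
\end{notation}

The union of a chain of such substructures is again one. Also, if $C \prec_n \sea$, then $C \prec_{n + 1} \sea$ if and only if every $\Pi_n$ formula over $C$ that has a solution in $\sea$ has a solution in $C$.

\begin{thm}[Generation]\label{generation-thm}
  If $A \prec B, C$ are models and $B \nf{A} C$, then $\cl (B \cup C)$ is a model.
\end{thm}
\begin{proof}
  We prove the following by induction on $n < \omega$. Note that $C$ is no longer required to be a model.
  \begin{itemize}
    \item[$(\ast)_n$] If $A \prec B$ are models, $A \subseteq C \prec_n \sea$, and $B \nf{A} C$, then $\cl (B \cup C) \prec_n \sea$.
  \end{itemize}

  Since $\cl (B \cup C)$ is a substructure, $(\ast)_0$ holds. Assume $(\ast)_n$, and let $A, B, C$ be as in $(\ast)_{n + 1}$. Set $N := \cl (B \cup C)$, so that $N \prec_n \sea$. For the next two claims, fix a $\Pi_n$ formula $\psi$ and tuples $b \in B$, $c \in C$ such that $\models \exists z\, \psi (z, b, c)$.

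  \underline{Claim 1}: There are a closure formula $\alpha$, a model $A' \succ A$, and tuples $u, v$ such that $b \nf{A} A'$, $c \nf{A} A'$, $u b \nf{A'} v c$, and
  $$
  \models \exists z \left(\alpha (z, u, v) \wedge \psi (z, b, c)\right).
  $$

  \underline{Proof of Claim 1}: We build a comb. For its spine, choose models $A = A_0 \prec A_1 \prec \ldots$ and tuples $c_j \in A_{j + 1}$ such that $c_j$ realizes $\tp (c / A)$ and $c_j \nf{A} A_j$. Let $A_\omega := \bigcup_{j < \omega} A_j$. For its teeth, choose by induction on $i < \omega$ a model $B_i \succ A_i$ and a tuple $b_i \in B_i$ such that:
  \begin{enumerate}
    \item $b_i$ realizes $\tp (b / A)$ and $b_i \nf{A} A_i$.
    \item $B_i \nf{A_i} A_\omega \cup \bigcup_{k < i} B_k$.
  \end{enumerate}
  This is possible by extension. By transitivity $b_i \nf{A} A_\omega$. Hence, by stationarity,
  $$
  \tp (b_i c_j / A) = \tp (b c / A) \quad \text{for all } i, j < \omega.
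  $$

  Let $W_0 := A_\omega$ and $W_{i + 1} := \cl (B_i \cup W_i)$. By Lemma \ref{cl-lem}, $W_i$ is algebraic over $A_\omega \cup \bigcup_{k < i} B_k$, so $B_i \nf{A_i} W_i$. Applying $(\ast)_n$ repeatedly, we see that $W_i \prec_n \sea$ for every $i$. By finite character,
  $$
  W := \bigcup_{i < \omega} W_i = \cl \Big(A_\omega \cup \bigcup_{i < \omega} B_i\Big).
  $$
  Thus $W \prec_n \sea$ and $W \models T$.

  If $j < i$, then $b_i$ and $c_j$ both belong to the model $B_i$, which therefore contains a solution of $\psi (z, b_i, c_j)$. As $\psi$ is $\Pi_n$ and $W \prec_n \sea$, we get $W \models \exists z\, \psi (z, b_i, c_j)$. Now $\Th (W)$ is a completion of $T$, so it is stable. Hence this formula cannot hold in $W$ \emph{exactly} when $j < i$. So there are $i \le j$ and $e \in W$ such that $\psi (e, b_i, c_j)$ holds in $W$, and hence in $\sea$.

  Let $Y := A_\omega \cup \bigcup_{k \neq i} B_k$. We check that $B_i \nf{A_i} Y$. Condition (2) for $i$ gives independence from the spine and the earlier teeth. For $k > i$, condition (2) for $k$ says that $B_k$ is independent from $B_i$ over the spine and the teeth $B_l$ with $l < k$, $l \neq i$. So the later teeth can be added one at a time by transitivity.

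  Since $e \in \cl (B_i \cup Y)$, there are $u \in B_i$, $v \in Y$, and a closure formula $\alpha$ such that $\models \alpha (e, u, v)$. We have $u b_i \nf{A_i} v c_j$ and $b_i \nf{A} A_i$. Because $i \le j$, we also have $c_j \nf{A} A_i$. Take an automorphism of $\sea$ that fixes $A$ and sends $b_i c_j$ to $b c$. The images of $A_i$, $u$, and $v$ are as required. $\dagger_{\text{Claim 1}}$

  \underline{Claim 2}: $\psi (z, b, c)$ has a solution in $N$.

  \underline{Proof of Claim 2}: Let $\alpha$ be given by Claim 1, and let $\theta (x', x; y', y)$ be the formula
  $$
  \exists z \left(\alpha (z, x', y') \wedge \psi (z, x, y)\right).
  $$
  It is $\Sigma_{n + 1}$. Choose a model $\widehat{C} \supseteq C$ with $B \nf{A} \widehat{C}$. By Claim 1 and Lemma \ref{reflection-lem} (where $C$ there stands for $\widehat{C}$ here), there are $u' \in B$ and $v' \in \widehat{C}$ such that $\models \theta (u', b; v', c)$.

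  Let $d (y', y)$ be the $\theta$-definition of $\tp (u' b / A)$. By Fact \ref{stable-facts}.(\ref{definability}), we may take it to be a positive Boolean combination of instances of $\theta$ over $A$. So it is $\Sigma_{n + 1}$, and so is the true statement $\exists y'\, d (y', c)$. Since $C \prec_{n + 1} \sea$, there is $v'' \in C$ with $\models d (v'', c)$. As $B \nf{A} C$, it follows that $\models \theta (u', b; v'', c)$. Because $\alpha$ is a closure formula, the witness for $z$ lies in $\cl (u' v'') \subseteq N$. $\dagger_{\text{Claim 2}}$

  It remains to allow arbitrary parameters from $N$. Let $\psi_0$ be $\Pi_n$, let $a \in N$, and assume that $\models \exists z\, \psi_0 (z, a)$. Pick a closure formula $\beta$ and $b \in B$, $c \in C$ with $\models \beta (a, b, c)$. By Lemma \ref{cl-lem}.(\ref{cl-3}), there are only finitely many tuples satisfying $\beta (x, b, c) \wedge \exists z\, \psi_0 (z, x)$, say exactly $m$. Consider the true statement
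  $$
  \exists x_1 z_1 \ldots x_m z_m \Big(\bigwedge_{k < l} x_k \neq x_l \;\wedge\; \bigwedge_{l} \big(\beta (x_l, b, c) \wedge \psi_0 (z_l, x_l)\big)\Big).
  $$
  After moving the quantifiers of $\beta$ to the front, it has the form $\exists w\, \psi (w, b, c)$ with $\psi$ a $\Pi_n$ formula. By Claim 2 it has witnesses in $N$. One of the $x_l$ must be $a$, so $\psi_0 (z, a)$ has a solution in $N$. Therefore $N \prec_{n + 1} \sea$.
\end{proof}

\begin{remark}
  Stability of $\Th (\sea)$ alone is not enough. Let $T$ be the theory of fields, with a symbol for the inverse, and let $\sea$ be algebraically closed. The compositum of two independent algebraically closed subfields is usually not algebraically closed.
\end{remark}

We now pass from pairs to trees.

\begin{defin}\label{tree-def}
  A \emph{tree} is a nonempty set $I$ of finite sequences that is closed under initial segments. We write $\eta \tleq \nu$ if $\eta$ is an initial segment of $\nu$, and $\eta^-$ for the immediate predecessor of $\eta$. A family of models $\seq{N_\eta : \eta \in I}$ is an \emph{independent tree} if for every $\eta \neq \seq{}$ we have $N_{\eta^-} \prec N_\eta$ and
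  $$
  N_\eta \nf{N_{\eta^-}} \bigcup \{N_\nu : \nu \in I,\ \eta \not\tleq \nu\}.
  $$
  For a subtree $J \subseteq I$, let $N_J := \cl (\bigcup_{\eta \in J} N_\eta)$. We call $N_I$ the \emph{closure} of the tree.
\end{defin}

\begin{cor}\label{tree-cor}
  Let $\seq{N_\eta : \eta \in I}$ and $\seq{N_\eta' : \eta \in I}$ be independent trees.
  \begin{enumerate}
    \item\label{tree-model} $N_J$ is a model for every subtree $J \subseteq I$.
    \item\label{tree-unique} If there are isomorphisms $f_\eta : N_\eta \cong N_\eta'$ such that $\eta \tleq \nu$ implies $f_\eta \subseteq f_\nu$, then $N_I \cong N_I'$.
  \end{enumerate}
\end{cor}
\begin{proof} \
  \begin{enumerate}
    \item For finite $J$ use induction on $|J|$. If $\eta \neq \seq{}$ is maximal in $J$ and $J_0 := J \setminus \{\eta\}$, then $N_J = \cl (N_\eta \cup N_{J_0})$ and $N_\eta \nf{N_{\eta^-}} N_{J_0}$, so Theorem \ref{generation-thm} applies. In general $N_J$ is the directed union of the models given by the finite subtrees of $J$.
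    \item Each $f_\eta$ is an elementary map of $\sea$. By the same induction and stationarity over $N_{\eta^-}'$, the map $\bigcup_{\eta \in J} f_\eta$ is elementary for every finite subtree $J$. So $\bigcup_{\eta \in I} f_\eta$ is elementary and extends to an automorphism of $\sea$. Automorphisms commute with $\cl$. \qedhere
  \end{enumerate}
\end{proof}

\section{Structure theory}\label{structure-sec}

\begin{hypothesis}
  Hypothesis \ref{stable-hyp} holds, and $\Th (\sea)$ is superstable with NDOP.
\end{hypothesis}

NDOP is a statement about a-models. We first transfer it to closures of arbitrary independent trees.

\begin{lem}\label{ndop-lem}
  Let $\seq{N_\eta : \eta \in I}$ be an independent tree and let $p \in S (N_I)$ be regular. Then $p \not\perp N_\eta$ for some $\eta \in I$.
\end{lem}
\begin{proof}
  Write $B := N_I$. We first treat a single amalgam.

  \underline{Claim}: Let $M_0 \prec M_1, M_2 \prec B$ with $M_1 \nf{M_0} M_2$. If $p \not\perp \cl (M_1 \cup M_2)$, then $p \not\perp M_1$ or $p \not\perp M_2$.

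  \underline{Proof of Claim}: Choose in turn a-models $M_0' \supseteq M_0$, $M_1' \supseteq M_0' M_1$, and $M_2' \supseteq M_0' M_2$ such that
  $$
  M_0' \nf{M_0} B, \qquad M_1' \nf{M_0' M_1} B, \qquad M_2' \nf{M_0' M_2} M_1' B.
  $$
  By transitivity, $M_1' \nf{M_0'} M_2'$, and $M_\ell' \nf{M_\ell} B$ for $\ell = 1, 2$. Let $M'$ be a-prime over $M_1' M_2'$. It contains $\cl (M_1 \cup M_2)$, so $p \not\perp M'$. By Fact \ref{orth-facts}.(\ref{orth-amodel}), $p$ is nonorthogonal to a regular $q \in S (M')$. By NDOP, $q \not\perp M_\ell'$ for some $\ell \in \{1, 2\}$. Then $p \not\perp M_\ell'$ by Fact \ref{orth-facts}.(\ref{orth-reg}), and $p \not\perp M_\ell$ by Fact \ref{orth-facts}.(\ref{orth-base}). $\dagger_{\text{Claim}}$

  By superstability, $p$ does not fork over $N_J$ for some finite subtree $J$. In particular $p \not\perp N_J$. Take a finite subtree $J$ of least size with $p \not\perp N_J$. If $J = \{\seq{}\}$, we are done. Otherwise let $\eta$ be maximal in $J$, and apply the claim to $N_{\eta^-}$, $N_\eta$, and $N_{J \setminus \{\eta\}}$. The last of these is a model by Corollary \ref{tree-cor}. By minimality of $J$, we get $p \not\perp N_\eta$.
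\end{proof}

The next definition, and the maximality argument that follows it, are those of \cite{shelah-buechler}. What is new is that the tree generates the whole model.

\begin{defin}
  A \emph{partial decomposition} of a model $M$ is an independent tree $\seq{N_\eta : \eta \in I}$, together with elements $a_\eta \in N_\eta^{\mathrm{eq}}$ for $\eta \neq \seq{}$, such that:
  \begin{enumerate}
    \item $N_\eta \na M$ and $\|N_\eta\| \le \kappa$.
    \item $p_\eta := \tp (a_\eta / N_{\eta^-})$ is regular, and $N_\eta$ is dominated by $a_\eta$ over $N_{\eta^-}$.
    \item If $\eta$ has length at least $2$, then $p_\eta \perp N_{\eta^{--}}$.
  \end{enumerate}
  It is a \emph{decomposition} of $M$ if in addition $M = N_I$.
\end{defin}

By independence the $a_\eta$ are pairwise distinct, so $|I| \le \|M\| + \kappa$.

\begin{thm}[Decomposition]\label{decomp-thm}
  Every model $M$ has a decomposition.
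\end{thm}
\begin{proof}
  Any $N_{\seq{}} \na M$ of size at most $\kappa$ gives a partial decomposition with one node. Partial decompositions are closed under increasing unions and have bounded size, so there is a maximal one. Let $N := N_I$ be its closure. Then $N \subseteq M$, and $N \prec M$ by Corollary \ref{tree-cor}.(\ref{tree-model}).

  Suppose that $N \neq M$. By Fact \ref{sb-facts}.(\ref{sb-regular}), some regular $p \in S (N)$ is realized in $M^{\mathrm{eq}}$. By Lemma \ref{ndop-lem} there is $\eta \in I$ with $p \not\perp N_\eta$. Take $\eta$ of least length. By Fact \ref{sb-facts}.(\ref{sb-three}), there is $b \in M^{\mathrm{eq}}$ such that $b \nf{N_\eta} N$ and $q := \tp (b / N_\eta)$ is regular and nonorthogonal to $p$. If $\eta \neq \seq{}$, then $p \perp N_{\eta^-}$, and so $q \perp N_{\eta^-}$. By Fact \ref{sb-facts}.(\ref{sb-hull}), there is $N' \na M$ of size at most $\kappa$ that contains $N_\eta b$ and is dominated by $b$ over $N_\eta$. By domination, $N' \nf{N_\eta} N$.

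  Attach $N'$ to the tree as a new immediate successor of $\eta$. We check that the tree stays independent. The condition in Definition \ref{tree-def} holds for the new node, and it is unchanged for $\nu \tleq \eta$. For any other $\nu$, let $Y$ be the union of the old models $N_\rho$ with $\nu \not\tleq \rho$. Then $N_\eta \subseteq Y$, so $N' \nf{Y} N_\nu$. Together with $N_\nu \nf{N_{\nu^-}} Y$, this gives $N_\nu \nf{N_{\nu^-}} Y N'$. We have found a larger partial decomposition, a contradiction.
\end{proof}

For a tree $I$ with no infinite branch, let $\rk (\eta) := \sup \{\rk (\nu) + 1 : \nu \in I,\ \nu^- = \eta\}$. The \emph{rank} of $I$ is $\rk (\seq{})$.

\begin{lem}\label{rank-lem}
  Let $\gamma$ be an ordinal such that every regular type has depth less than $\gamma$. Then the tree of any decomposition has no infinite branch and has rank at most $\gamma$.
\end{lem}
\begin{proof}
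  It is enough to show that $\Dp (p_\nu) < \Dp (p_\eta)$ whenever $\nu^- = \eta \neq \seq{}$. Choose an a-model $A \succ N_{\eta^-}$ with $A \nf{N_{\eta^-}} N_\eta$. Then $\tp (a_\eta / A)$ is parallel to $p_\eta$, and $p_\nu \perp A$ by Fact \ref{orth-facts}.(\ref{orth-base}).

  Moreover $N_\eta$ is dominated by $a_\eta$ over $A$. Indeed, if $a_\eta \nf{A} Y$, then $a_\eta \nf{N_{\eta^-}} A Y$. Hence $N_\eta \nf{N_{\eta^-}} A Y$, and so $N_\eta \nf{A} Y$.

  Let $b \in N_\eta$ be a finite tuple over which $p_\nu$ does not fork. By Fact \ref{orth-facts}.(\ref{orth-dom}), $b$ lies in an a-prime model over $A a_\eta$. So $p_\nu$ is parallel to a regular type over that model, and this type is orthogonal to $A$. By the definition of depth, $\Dp (p_\nu) < \Dp (p_\eta)$.
\end{proof}

\section{The main gap in universal theories}

We drop the standing hypotheses and put the pieces together. Recall that a complete theory is good if it is superstable, has NDOP, and is shallow.

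\begin{thm}\label{main-thm}
  Let $T$ be a first-order theory that admits intersections, in a vocabulary of size at most $\kappa \ge \aleph_0$.
  \begin{enumerate}
    \item\label{main-many} If some completion of $T$ is not good, then $I (\lambda, T) = 2^\lambda$ for all $\lambda > 2^\kappa$.
    \item\label{main-few} If every completion of $T$ is good, then there is $\gamma < (2^\kappa)^+$ such that:
      \begin{enumerate}
        \item Every $M \models T$ is the closure of an independent tree, of rank at most $\gamma$, of elementary submodels of size at most $\kappa$.
        \item $I (\aleph_\alpha, T) \le \beth_{\gamma + 1} (|\alpha| + \kappa)$ for all $\alpha$.
      \end{enumerate}
  \end{enumerate}
\end{thm}
\begin{proof}
  Part (\ref{main-many}) is Fact \ref{shelah-facts}.(\ref{nonstructure}). Assume now that every completion is good. There are at most $2^\kappa$ completions and $(2^\kappa)^+$ is regular. So by Fact \ref{shelah-facts}.(\ref{depth-bound}), a single $\gamma < (2^\kappa)^+$ exceeds all the depths in all of them. Every completion is stable, so Section \ref{structure-sec} applies to each of them. Thus (a) follows from Theorem \ref{decomp-thm} and Lemma \ref{rank-lem}.

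  For (b), take $M \models T$ of size $\aleph_\alpha$, with a decomposition $\seq{N_\eta : \eta \in I}$. By induction on the length $\ell (\eta)$ of $\eta$, choose injections $e_\eta : N_\eta \rightarrow \kappa \times (\ell (\eta) + 1)$ with $e_{\eta^-} \subseteq e_\eta$. Label $\eta$ by the structure on the range of $e_\eta$ that makes $e_\eta$ an isomorphism. There are at most $2^\kappa$ possible labels.

  Suppose that $M$ and $M'$ have isomorphic labelled trees, and identify the two trees. The roots are isomorphic, so $M \equiv M'$ and we may place both in one monster model. The maps $(e_\eta')^{-1} \circ e_\eta$ are isomorphisms $N_\eta \cong N_\eta'$ that increase along the tree. By Corollary \ref{tree-cor}.(\ref{tree-unique}), $M \cong M'$.

  It remains to count labelled trees. Let $\mu := |\alpha| + \kappa$, and note that there are at most $\mu$ cardinals less than or equal to $\aleph_\alpha + \kappa$. Let $n_\beta$ be the number of isomorphism types of labelled trees of size at most $\aleph_\alpha + \kappa$ and rank at most $\beta$. Such a tree is determined by the label of its root, together with the number of times each labelled tree of smaller rank occurs immediately above the root. Hence
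  $$
  n_\beta \le 2^\kappa \cdot \mu^{\sum_{\xi < \beta} n_\xi}.
  $$
  By induction on $\beta$, the exponent is at most $\beth_\beta (\mu)$ and $n_\beta \le \beth_{\beta + 1} (\mu)$. Now take $\beta = \gamma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{abstract-thm} and \ref{abstract-thm-2}]
  A universal theory admits intersections, and its closure operator is the generated substructure. Apply Theorems \ref{main-thm} and \ref{generation-thm}.
\end{proof}

The extra generality of Theorem \ref{main-thm} lets us reach universal classes that are not elementary.

\begin{defin}\label{loc-elem-def}
  A universal class $K$ is \emph{locally elementary} if there are a universal first-order theory $T_0$ and a set $R$ of quantifier-free first-order formulas in one variable, closed under finite disjunctions, such that:
  \begin{enumerate}
    \item $K$ is the class of models of $T_0$ that satisfy $\forall x \bigvee_{\rho \in R} \rho (x)$.
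    \item\label{bounded-ops} For each $\rho \in R$ and each function symbol $f$, constants included, there is $\rho' \in R$ such that in every member of $K$, $f$ sends tuples of solutions of $\rho$ to solutions of $\rho'$.
  \end{enumerate}
\end{defin}

Examples are the torsion modules over a commutative domain, and the rooted trees of height at most $\omega$ with their predecessor function. One obtains further examples from these by adding relation symbols and arbitrary universal first-order axioms.

\begin{cor}\label{loc-elem-cor}
  Let $K$ be a locally elementary universal class in a vocabulary of size at most $\kappa \ge \aleph_0$. Either $I (\lambda, K) = 2^\lambda$ for all $\lambda > 2^\kappa$, or there is $\gamma < (2^\kappa)^+$ such that $I (\aleph_\alpha, K) \le \beth_{\gamma + 1} (|\alpha| + \kappa)$ for all $\alpha$.
\end{cor}
\begin{proof}
  We allow empty sorts and the empty structure, which does not affect the count. Associate with each $M \in K$ a many-sorted relational structure $M^\sharp$ as follows. For each $\rho \in R$ it has a sort $S_\rho$, which is a copy of $\rho (M)$. For each quantifier-free $\varphi (x_1, \ldots, x_n)$ and each choice of sorts for the variables, it has a relation interpreted by $\varphi$. In particular it records when elements of two sorts are copies of the same element. Then $M \cong M'$ if and only if $M^\sharp \cong (M')^\sharp$, and $\|M\| \le \|M^\sharp\| \le \|M\| + \kappa$. Let $T^\sharp$ be the common theory of the structures $M^\sharp$.

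  \underline{Claim 1}: Let $M \in K$. A substructure $N$ of $M^\sharp$ is a model of $T^\sharp$ if and only if $N = M_0^\sharp$ for some substructure $M_0$ of $M$.

  \underline{Proof of Claim 1}: One direction holds because $K$ is closed under substructures. For the other, note that for each term $t$, each $\rho \in R$, and each choice of sorts for $x$, the theory $T^\sharp$ says that if $\rho (t (x))$ holds, then some element of $S_\rho$ is equal to $t (x)$. Let $M_0$ be the set of elements of $M$ with a copy in $N$. Every element of $M$ satisfies some $\rho$, so these sentences show that $M_0$ is closed under terms. They also show that $N$ contains all the copies of the elements of $M_0$. $\dagger_{\text{Claim 1}}$

  \underline{Claim 2}: Every model $N$ of $T^\sharp$ is isomorphic to $M^\sharp$ for some $M \in K$.

  \underline{Proof of Claim 2}: $N$ embeds into an ultraproduct $\prod_i M_i^\sharp / U$ with each $M_i \in K$. Let $M^\ast$ be the set of elements of $\prod_i M_i / U$ that satisfy some $\rho \in R$. By Definition \ref{loc-elem-def}.(\ref{bounded-ops}) and {\L}o\'s's theorem, $M^\ast$ is a substructure. So $M^\ast \in K$, and $(M^\ast)^\sharp \cong \prod_i M_i^\sharp / U$. Now use Claim 1. $\dagger_{\text{Claim 2}}$

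  By the two claims, $T^\sharp$ admits intersections, and $I (\lambda, T^\sharp) = I (\lambda, K)$ for $\lambda > \kappa$. The vocabulary of $T^\sharp$ has size at most $\kappa$, so Theorem \ref{main-thm} applies. For $\aleph_\alpha \le \kappa$ the bound is trivial.
\end{proof}

There is also a consequence for theories with no closure property at all.

\begin{cor}\label{closed-sets-cor}
  Let $T$ be any first-order theory. The main gap holds for the class of definably closed subsets of models of $T$, and for the class of algebraically closed subsets, both counted up to elementary bijections. In particular, it holds for every theory with definable Skolem functions.
\end{cor}
\begin{proof}
  Pass to the relational vocabulary with a symbol $R_\varphi$ for each formula $\varphi$. Let $T^\ast$ consist of the universal consequences of $T$ in this vocabulary, together with the sentences
  $$
  \forall y \left(R_{\exists^{= k} z \varphi} (y) \rightarrow \exists^{\ge k} z\, R_\varphi (z, y)\right).
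  $$
  In the first case we take only $k = 1$, and in the second we take all $k < \omega$. The models of $T^\ast$ are the closed sets in question, and their isomorphisms are the elementary bijections. An intersection of closed sets is closed, so Theorem \ref{main-thm} applies to $T^\ast$. If $T$ has definable Skolem functions, then its nonempty definably closed sets are exactly its models.
\end{proof}

\begin{remark}\label{limit-rmk}
  We do not know how to remove condition (\ref{bounded-ops}) from Definition \ref{loc-elem-def}. Consider the universal class of pairs $(G, X)$, where $G$ is an abelian group whose elements have finite squarefree order, and $X$ is either empty or a $G$-torsor, equipped with the action and the subtraction map $X \times X \rightarrow G$. A member is determined by countably many dimensions and by whether $X$ is empty, so the class has few models. However, when all the dimensions are infinite, the equivalence relations $x - y \in n G$ make the theory of $X$ unsuperstable. Compactness produces the associated nonstructure only outside the class. A proof of Conjecture \ref{conj-univ} in general will therefore need a substitute for Fact \ref{sb-facts}.
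\end{remark}

\end{document}
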